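\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[english]{babel}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\NM}{N\subset M}
\newcommand{\tT}{\tilde T}
\newcommand{\tS}{\tilde S}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Lcb}{\Lambda_{\mathrm{cb}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\QN}{\operatorname{QN}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ootimes}{\mathbin{\overline\otimes}}
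\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Weak amenability and rigidity of symmetric enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symmetric enveloping algebra of a hyperfinite Temperley-Lieb-Jones subfactor of index larger than $4$ remembers the index, even up to stable isomorphism.
We introduce an Akemann-Ostrand property for subfactors and establish it for Temperley-Lieb-Jones subfactors and for free products of fusion categories.
Given a hyperfinite subfactor $\NM$ with this property and with Cowling-Haagerup constant $1$, we show that an amenable subfactor of the symmetric enveloping algebra either embeds into $M\ootimes M^\op$ in the sense of Popa or has an amenable quasi-normalizer.
\end{abstract}
\maketitle

\section*{Introduction and main results}

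Since the work of Jones \cite{J}, a subfactor $\NM$ has been studied through its index and its standard invariant. Popa proved that the standard invariant classifies amenable subfactors \cite{P94,P99}. He also attached to any extremal subfactor an inclusion of II$_1$ factors
$$T=M\ootimes M^\op\subset S,$$
the symmetric enveloping inclusion \cite{P99}. One thinks of $S$ as a crossed product of $T$ by the standard invariant. The factor $S$ is hyperfinite exactly when $\NM$ is amenable, and in that case it keeps no information about the subfactor. This article is about what $S$ remembers otherwise.

The basic non-amenable standard invariants are the Temperley-Lieb-Jones (TLJ) ones, with principal graph $A_\infty$ and index larger than $4$. Hyperfinite subfactors with such an invariant were constructed by Ocneanu and Schou \cite{Sch}, Bisch \cite{Bi}, Bisch and C\'aceres \cite{BC}, and Kitamura \cite{Ki}. The $L^2$-Betti numbers of all TLJ invariants vanish \cite{PSV}, so they cannot separate the resulting factors $S$.

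For groups, weak amenability is the key to questions of this kind. Ozawa and Popa used it to locate the amenable subalgebras that have a large normalizer \cite{OP}. Popa and Vaes then proved that crossed products by free or hyperbolic groups have a unique Cartan subalgebra, and deduced that the factor $L^\infty(X)\rtimes\mathbb F_n$ of a free ergodic probability measure preserving action remembers $n$ \cite{PV1,PV2}. Brothier defined weak amenability and the Cowling-Haagerup constant $\Lcb(N,M)$ for subfactors \cite{Br}. He showed that free products of amenable standard invariants have constant $1$. Popa and Vaes obtained the same value for TLJ subfactors \cite{PV3}, building on work of De Commer, Freslon and Yamashita \cite{DFY}. To our knowledge, no rigidity theorem has so far been derived from this notion.

There are two obstacles. First, the proofs in \cite{PV1,PV2} start with the comultiplication $B\rtimes\Gamma\to(B\rtimes\Gamma)\ootimes L(\Gamma)$, and a subfactor comes with no such map. Isono's extension to free quantum groups \cite{Is} also takes place in a tensor product. Second, $T$ is only quasi-regular in $S$, so that a theorem on normalizers does not identify it. The method of \cite{OP} was extended to stable normalizers by Boutonnet, Houdayer and Vaes \cite{BHV}. Quasi-normalizers in free group factors are understood through random matrices \cite{HJK}, a tool that is not available here.

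In the present article we overcome both obstacles. Our main result, Theorem \ref{theo:index}, is the following.

\medskip
\emph{If two hyperfinite TLJ subfactors of index larger than $4$ have stably isomorphic symmetric enveloping algebras, then they have the same index.}
\medskip

Section \ref{sec:notations} fixes the notations. In section \ref{sec:AO}, we define property (AO) for subfactors and check it for TLJ subfactors and for free products of fusion categories. The model is the work of Vergnioux and Vaes on free orthogonal quantum groups \cite{Ve,VV}. In section \ref{sec:infinity}, we construct a von Neumann algebra that replaces the comultiplication. In section \ref{sec:QN}, we consider a hyperfinite subfactor with property (AO) and $\Lcb(N,M)=1$. We prove that an amenable subfactor of $S$ either embeds into $T$ or has an amenable quasi-normalizer. The functionals used there come from \cite{OP}, and the idea of studying them in a standard form comes from \cite{PV1}. The new point is that the resulting central state does not change when one passes to a corner or to a subfactor of finite index. It follows that $S$ determines $T$ up to commensurability. In section \ref{sec:index}, we show that the index can be read off from this commensurability class. For this we view the fusion algebra as a Hecke algebra of $T\subset S$, as in \cite{PV3,PSV}.

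\section{Notations and setup}\label{sec:notations}

By a subfactor $\NM$ we mean an extremal finite index inclusion of II$_1$ factors with separable predual. We use freely that amenability, injectivity and hyperfiniteness coincide \cite{C}. Let $(H_k)_{k\in K}$ be the irreducible $M$-bimodules occurring in the Jones tower. We write $H_0=L^2(M)$, we let $H_{\bar k}$ be the conjugate of $H_k$, and we let $d_k$ be its dimension. The following description of the symmetric enveloping inclusion $T\subset S$ is due to Popa and Masuda, see also \cite[Sections 2 and 5]{Br}.

\begin{prop}[\cite{P99,Ma}]\label{prop:SE}
We have $T'\cap S=\C$ and
$$L^2(S)=\bigoplus_{k\in K}L_k,\qquad L_k=H_k\otimes\overline H_k^\op .$$
The $T$-bimodules $L_k$ are irreducible and pairwise non-isomorphic. They have left and right dimension $d_k^2$, and $L_k^*=L_{\bar k}$. The component $L_i\otimes_TL_j\to L_k$ of the multiplication $m$ is
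\begin{equation}\label{eq:mult}
\Big(\frac{d_id_j}{d_k}\Big)^{1/2}\sum_t t^*\otimes\bar t^{\,*},
\end{equation}
where $t$ runs over an orthonormal basis of isometries $H_k\to H_i\otimes_MH_j$. The factor $S$ is amenable if and only if $M$ is hyperfinite and the standard invariant is amenable.
\end{prop}

Let $T_1,T_2\subset S$ be irreducible subfactors and let $X\subset L^2(S)$ be a bifinite $T_1$-$T_2$-bimodule. If $(y_\alpha)$ is a finite right basis of $X$, then $\sum y_\alpha y_\alpha^*$ commutes with $T_1$, so it is the scalar $\dim X_{T_2}$. Hence $y_\alpha\in S$, and the same holds for left bases. It follows that the multiplication maps $X\otimes_{T_2}L^2(S)\to L^2(S)$ and $L^2(S)\otimes_{T_1}X\to L^2(S)$ are bounded. We denote them by $m$ as well. The span $S_0$ of the spaces $L_k\cap S$ is a weakly dense $*$-subalgebra of $S$.

Let $\cB=\la S,e_T\ra$ be the basic construction, with its trace $\Tr(xe_Ty)=\tau(xy)$. It is injective when $M$ is hyperfinite. The projection onto $L_k$ is $P_k=\sum y_\alpha e_Ty_\alpha^*$, where $(y_\alpha)$ is a right basis of $L_k$. The $P_k$ are the minimal projections of $T'\cap\cB=\ell^\infty(K)$. For $F\subset K$ finite, we put $P_F=\sum_{k\in F}P_k$.

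By \cite[Section 2]{Br}, the equality $\Lcb(N,M)=1$ means that there are finitely supported functions $c_n:K\to\C$, tending pointwise to $1$, such that the maps
\begin{equation}\label{eq:phi}
\varphi_n=\sum_kc_n(k)P_k|_S:S\longrightarrow S_0\quad\text{satisfy}\quad\|\varphi_n\|_\cb\leqslant1 .
\end{equation}
Then $\|\varphi_n(x)-x\|_2\to0$ for every $x\in S$.

We write $\tau_r$ for the non-normalized trace of $M_r(S)$. Let $A\subset pM_r(S)p$ be a von Neumann subalgebra. Following Popa \cite{P06}, we write $A\prec T$ if $A'\cap pM_r(\cB)p$ contains a non-zero projection of finite trace. The relation $A\not\prec T$ is inherited by corners, matrix amplifications and finite index subfactors of $A$. It is also inherited by direct sums of embeddings. If $A\subset S$ is a subfactor, then $\QN(A)$ is the von Neumann algebra generated by the $x\in S$ for which the closed span of $AxA$ is a bifinite $A$-bimodule. We say that $A$ is quasi-regular if $\QN(A)=S$. This is the case for $T$.

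For a general von Neumann algebra $\cN$ we use Haagerup's spaces $L^p(\cN)$, with $J\xi=\xi^*$ on $L^2(\cN)$, see \cite{Te,Ta}. A normal positive functional is the vector functional of a unique $\xi\in L^2(\cN)_+$, called its positive vector, and its density is $\xi^2$. For positive vectors we have $\la\xi,\eta\ra\geqslant0$ and the Powers-St\o rmer inequality $\|\xi-\eta\|_2^2\leqslant\|\xi^2-\eta^2\|_1$. Moreover, $\xi^2\leqslant\eta^2$ implies $\xi\leqslant\eta$. A faithful normal conditional expectation $E:\cN\to\cQ$ induces a $\cQ$-bimodular inclusion $L^2(\cQ)\subset L^2(\cN)$, which sends the positive vector of $\omega$ to that of $\omega\circ E$. The projection onto $L^2(\cQ)$ implements $E$, both on the left and on the right, and $\cN L^2(\cQ)$ is total in $L^2(\cN)$.

\section{Property (AO) for subfactors}\label{sec:AO}

In this section, tensor products of $T$-bimodules are taken over $T$.

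\begin{defi}\label{defi:AO}
The subfactor $\NM$ has property (AO) if there exist
\begin{itemize}
\item a finite sum $X=X^*$ of bimodules $L_k$ such that $T$ and $X\cap S$ generate the algebra $S_0$, and
\item a $T$-bimodular isometry $V:L^2(S)\to L^2(S)\otimes L^2(S)$,
\end{itemize}
such that the maps
\begin{align*}
D&=Vm-(m\otimes1)(1\otimes V)\quad\text{on }X\otimes L^2(S),\\
D'&=Vm-(1\otimes m)(V\otimes1)\quad\text{on }L^2(S)\otimes X
\end{align*}
satisfy $\|D(1\otimes P_F^\perp)\|\to0$ and $\|D'(P_F^\perp\otimes1)\|\to0$ as the finite set $F$ increases to $K$.
\end{defi}

By \eqref{eq:mult}, the first condition holds as soon as the corresponding $H_k$ generate the category. The isometry $V$ will be obtained by cutting a word at a random position.

\begin{lemma}\label{lemma:cut}
Write $L^2(S)=\bigoplus_{n\geqslant0}X_n$, where each $X_n=X_n^*$ is a finite sum of bimodules $L_k$. Assume that $T$ and $X_1\cap S$ generate $S_0$, and that multiplication on $X_1\otimes X_n$ is a sum of three maps $m^\eps:X_1\otimes X_n\to X_{n+\eps}$ with $\eps\in\{-1,0,1\}$. Suppose that there are $T$-bimodular isometries $W_{i,j}:X_{i+j}\to X_i\otimes X_j$ such that
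$$\eta_i=\sup_{j,\eps}\|(m^\eps\otimes1)(1\otimes W_{i,j})-W_{i+\eps,j}m^\eps\|\longrightarrow0\quad\text{as }i\to\infty,$$
and such that the mirror condition holds for right multiplication by $X_1$. Then $\NM$ has property (AO).
\end{lemma}

\begin{proof}
Put $X=X_1$ and define $V$ on $X_n$ by $V=(n+1)^{-1/2}\sum_{i+j=n}W_{i,j}$. Let $D_n^\eps$ be the restriction of $Vm^\eps-(m^\eps\otimes1)(1\otimes V)$ to $X_1\otimes X_n$. It takes its values in the orthogonal sum of the spaces $X_{n+\eps-j}\otimes X_j$. The component of index $j\leqslant n-1$ has norm at most $\eta_{n-j}(n+1)^{-1/2}+O(n^{-3/2})$. The components of index $n$ and $n+1$ have norm $O(n^{-1/2})$. Therefore
$$\|D_n^\eps\|^2\leqslant\frac2{n+1}\sum_{i=1}^n\eta_i^2+O(1/n)\longrightarrow0 .$$
For fixed $\eps$, the operators $D_n^\eps$ have orthogonal domains and orthogonal ranges. This gives the condition on $D$. The one on $D'$ is symmetric.
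\end{proof}

\begin{prop}\label{prop:TLJ}
A TLJ subfactor of index larger than $4$ has property (AO) and Cowling-Haagerup constant $1$.
\end{prop}

\begin{proof}
The value of the constant is proved in \cite[Section 7]{PV3}. Write the index as $(q+q^{-1})^2$ with $0<q<1$, and put $[n]=(q^{-n}-q^n)/(q^{-1}-q)$. Let $f_n$ be the Jones-Wenzl projections. We have $K=\N$, $H_k=f_{2k}$ and $d_k=[2k+1]$.

Let $w_{a,b}:f_{a+b}\to f_a\otimes f_b$ be the inclusion. Consider the isometries $t_n^\pm:f_{n\pm1}\to f_1\otimes f_n$ given by
$$t_n^+=w_{1,n},\qquad t_n^-=\Big(\frac{[n]}{[n+1]}\Big)^{1/2}(1\otimes f_n)(\mathrm{cup}\otimes f_{n-1}).$$
The normalization is correct because the partial trace of $f_n$ is $\frac{[n+1]}{[n]}f_{n-1}$. We write $\approx$ when a difference tends to $0$ in norm as $a\to\infty$, uniformly in $b$. We claim that
\begin{equation}\label{eq:strand}
(1\otimes w_{a,b})\,t^\pm_{a+b}\approx(t_a^\pm\otimes1)\,w_{a\pm1,b}.
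\end{equation}
For the sign $+$ this is an equality. For the sign $-$, put $n=a+b$. Both sides are isometries defined on the irreducible object $f_{n-1}$. Since $f_n$ absorbs $f_a\otimes f_b$, their inner product is
$$\Big(\frac{[a][n]}{[a+1][n+1]}\Big)^{1/2}\frac{[n+1]}{[n]}=\Big(\frac{[a][n+1]}{[a+1][n]}\Big)^{1/2}.$$
This tends to $1$ uniformly in $n\geqslant a$, and the claim follows.

For two signs $\sigma,\sigma'$, put $u_n^{\sigma\sigma'}=(1\otimes t_n^\sigma)t_{n+\sigma}^{\sigma'}$. Two applications of \eqref{eq:strand} give
$$(1\otimes1\otimes w_{a,b})\,u_{a+b}^{\sigma\sigma'}\approx(u_a^{\sigma\sigma'}\otimes1)\,w_{a+\sigma+\sigma',b}.$$
For $k\geqslant1$ and $\eps\in\{-1,0,1\}$, choose an isometry $s_k^\eps:H_{k+\eps}\to H_1\otimes H_k$. Inside $f_1\otimes f_1\otimes f_{2k}$ it is a linear combination of the $u_{2k}^{\sigma\sigma'}$ with $\sigma+\sigma'=2\eps$, with coefficients of modulus at most $1$. Take $a=2i$ and $b=2j$. We obtain
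$$(1\otimes w_{2i,2j})\,s_{i+j}^\eps\approx(u\otimes1)\,w_{2i+2\eps,2j}$$
for some morphism $u:H_{i+\eps}\to f_1\otimes f_1\otimes H_i$. Composing with the projection $f_2$ on the first two strands does not change the left-hand side. So we may take $u=zs_i^\eps$ for a scalar $z$, and then assume that $|z|=1$. The three isometries $s_k^\eps$ have orthogonal ranges with sum $1$. Hence
$$(s_i^{\eps}\otimes1)^*(1\otimes w_{2i,2j})\approx z\,w_{2i+2\eps,2j}(s_{i+j}^\eps)^*.$$

Put $X_n=L_n$ and $W_{i,j}=w_{2i,2j}\otimes\bar w_{2i,2j}$. Tensor the last relation with its conjugate, which removes $z$. By \eqref{eq:mult}, the map $m^\eps$ on $X_1\otimes X_k$ is $(d_1d_k/d_{k+\eps})^{1/2}(s_k^\eps\otimes\bar s_k^\eps)^*$, and the scalar in this formula converges as $k\to\infty$. Thus $\eta_i\to0$. The mirror condition follows by reflecting the diagrams, and Lemma \ref{lemma:cut} applies.
\end{proof}

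\begin{prop}\label{prop:free}
Suppose that the category generated by the $H_k$ is a free product of finitely many fusion categories. Then $\NM$ has property (AO) and Cowling-Haagerup constant $1$.
\end{prop}

\begin{proof}
The value of the constant is given by \cite[Section 5]{Br}. The set $K$ consists of the reduced words. Let $X_n$ be the sum of the $L_k$ over the words of length $n$. If $k=k'k''$ is reduced, then multiplication is a unitary from $L_{k'}\otimes L_{k''}$ onto $L_k$ by \eqref{eq:mult}. The inverses of these unitaries define the $W_{i,j}$. When $k'$ has length at least $2$, multiplying it on the left by a letter does not affect its last letter. By associativity, $\eta_i=0$ for $i\geqslant2$. The mirror condition is proved in the same way.
\end{proof}

\section{The bimodule at infinity}\label{sec:infinity}

In this section and the next one, $\NM$ is a hyperfinite subfactor with property (AO) and $\Lcb(N,M)=1$. We fix $X$ and $V$ as in Definition \ref{defi:AO}, maps $\varphi_n$ as in \eqref{eq:phi}, and a free ultrafilter $\cU$ on $\N$. Since $\cB$ is injective, Wittstock's theorem extends each $\varphi_n$ to a complete contraction $\tilde\varphi_n:\cB\to\cB$. These extensions are fixed once and for all.

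Let $P$ be an amenable tracial von Neumann algebra. We write $a^\circ$ for the element of $P^\op$ corresponding to $a\in P$. Call a $T$-$P$-bimodule $\cK$ universal if every $T$-$P$-bimodule embeds in a multiple of $\cK$. For instance, one may take the direct sum of all cyclic bimodules.

\begin{defi}
Let $\cK$ be universal. We denote by $\cN_P$ the von Neumann algebra generated by $S$ and $P^\op$ on $L^2(S)\otimes_T\cK$. We denote by $\cQ_P$ its subalgebra generated by $T$ and $P^\op$.
\end{defi}

These algebras do not depend on the choice of $\cK$. For every $T$-$P$-bimodule $\cL$, the algebra $\cQ_P$ acts normally on $\cL$, and $\cN_P$ acts normally on $L^2(S)\otimes_T\cL$. The action of $\cQ_P$ on $\cK$ is faithful. We drop the index $P$ when there is no ambiguity.

\begin{lemma}\label{lemma:N}
There is a faithful normal conditional expectation $E:\cN\to\cQ$ such that $E(xa^\circ)=E_T(x)a^\circ$. Left multiplication gives an identification
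$$L^2(\cN)=L^2(S)\otimes_TL^2(\cQ).$$
The resulting action of $\cB$ on $L^2(\cN)$ commutes with the left action of $P^\op$ and with the right action of $\cQ$. It satisfies $JP_kJ=P_{\bar k}$.
\end{lemma}

\begin{proof}
Let $E$ be the compression to $1\otimes\cK$. Suppose that $z\in\cN$ vanishes on $1\otimes\cK$. By universality, it vanishes on $1\otimes\cL\subset L^2(S)\otimes_T\cL$ for every $\cL$. Take $\cL=L_k\otimes_T\cK$. The bounded map
$$m\otimes1:L^2(S)\otimes_TL_k\otimes_T\cK\longrightarrow L^2(S)\otimes_T\cK$$
intertwines $S$ and $P^\op$, hence $\cN$. It sends $1\otimes\cL$ onto $L_k\otimes_T\cK$. So $z$ vanishes on every $L_k\otimes_T\cK$, and $z=0$. Thus $E$ is faithful.

The map $y\otimes\eta\mapsto y\eta$ is isometric because $E$ restricts to $E_T$ on $S$. It has dense range because $S\cQ$ spans a weakly dense subspace of $\cN$. The commutation relations are then clear.

For $z\in\cN$, put $z_k=\sum y_\alpha E(y_\alpha^*z)$, where $(y_\alpha)$ is a right basis of $L_k$. The map $z\mapsto z_k$ is normal and sends $xa^\circ$ to $P_k(x)a^\circ$. Hence $(z_k)^*=(z^*)_{\bar k}$ for all $z$. Realize $L^2(\cN)$ as the GNS space of $\phi\circ E$, where $\phi$ is a faithful normal semifinite weight on $\cQ$. Then $P_k$ implements $z\mapsto z_k$. So the Tomita operator intertwines $P_k$ and $P_{\bar k}$ for every $k$, and so does its polar part $J$.
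\end{proof}

\begin{defi}
Let $\cH_P$ be the set of vectors $\xi$ in the Hilbert space ultrapower $L^2(\cN_P)_\cU$ such that $P_k\xi=0$ for all $k\in K$, and such that the functionals $s\mapsto\la s\xi,\xi\ra$ and $s\mapsto\la\xi s,\xi\ra$ are normal on $S$.
\end{defi}

This is a closed subspace, and it is invariant under $J$. If $s\in S_0$ and $k\in K$, then $P_ks=P_ksP_F$ for some finite set $F$. So $\cH_P$ is invariant under left multiplication by $S_0$, and then by $S$ because of normality. Hence $\cH_P$ is a Hilbert $S$-bimodule.

Call a bounded operator $b:L^2(\cN_P)\to L^2(\cN_{P'})$ \emph{admissible} if it intertwines the actions of $\cB$ and the right actions of $S$. Its adjoint is then admissible too, and $b$ maps $\cH_P$ into $\cH_{P'}$. Left and right multiplications by $P^\op$ are admissible.

\begin{prop}\label{prop:Xi}
For every $P$ there is a unital completely positive map $\Xi:\cB\to B(\cH_P)$ with the following properties.
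\begin{enumerate}
\item $\Xi(sxs')=s\,\Xi(x)s'$ for $s,s'\in S$ and $x\in\cB$.
\item $\Xi(x)$ commutes with the right action of $S$.
\item $\Xi(x)b=b\,\Xi(x)$ for every admissible operator $b$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} We still write $V$ for the isometry
$$V\otimes1:L^2(\cN)\longrightarrow L^2(S)\otimes_TL^2(\cN).$$
We show that, in the ultrapower,
\begin{equation}\label{eq:equiv}
V(s\xi)=(s\otimes1)V\xi\quad\text{and}\quad V(\xi s)=(V\xi)s\qquad(s\in S_0,\ \xi\in\cH_P).
\end{equation}
This is clear for $s\in T$, so it is enough to treat $s\in X\cap S$. Let $\ell_s:L^2(S)\to X\otimes_TL^2(S)$ be the map $y\mapsto s\otimes y$. We have $Vs-(s\otimes1)V=D\ell_s\otimes1$. Since $\xi=P_F^\perp\xi$ for every $F$, property (AO) gives the first equality.

By Lemma \ref{lemma:N}, we have $L^2(\cQ)s=J(s^*L^2(\cQ))\subset X\otimes_TL^2(\cQ)$. So right multiplication by $s$ restricts to a bounded left $T$-modular map $r_s:L^2(\cQ)\to X\otimes_TL^2(\cQ)$. On the whole of $L^2(\cN)$, it equals $(m\otimes1)(1\otimes r_s)$. Therefore
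$$V(\xi s)-(V\xi)s=(D'\otimes1)(1\otimes r_s)\xi .$$
The operator $1\otimes r_s$ intertwines the projections $P_F^\perp$ on the first tensor factor. Property (AO) gives the second equality.

\textbf{Step 2.} For $x\in\cB$, the operator $V^*(x\otimes1)V$ on $L^2(S)$ belongs to $\cB$. Let $\Phi(x)$ be the compression to $\cH_P$ of its action on $L^2(\cN)_\cU$. The map $\Phi$ is unital, completely positive, and satisfies (3). By \eqref{eq:equiv}, we have $\Phi(s)\xi=s\xi$ for $s\in S_0$, and $\Phi(x)$ commutes with the right action of $S_0$. This action is normal, so $\Phi$ satisfies (2).

We do not know that $\Phi$ is normal on $S$, so we replace it by the pointwise weak limit
$$\Xi(x)=\lim_{n\to\cU}\Phi(\tilde\varphi_n(x)).$$
This is a complete contraction satisfying (2) and (3). If $s\in S$, then $\varphi_n(s)\in S_0$ is bounded and tends to $s$ in $L^2$. So $\Xi(s)$ is left multiplication by $s$. In particular $\Xi$ is unital, hence completely positive, and $S$ lies in its multiplicative domain. This proves (1).
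\end{proof}

\section{Quasi-normalizers}\label{sec:QN}

Let $\pi:P\to M_r(S)$ be a normal $*$-homomorphism, not necessarily unital, and put $p=\pi(1)$. We view $P^\op$ diagonally in $M_r(\cN_P)$. We identify $L^2(M_r(\cN_P))$ with $M_r(L^2(\cN_P))$, and we apply $\varphi_n$, $\Xi$ and admissible operators entrywise.

\begin{lemma}\label{lemma:vectors}
The formula
$$\mu_n(xa^\circ)=\tau_r(\varphi_n(x)\pi(a))\qquad(x\in M_r(S),\ a\in P)$$
defines a normal functional on $M_r(\cN_P)$. Put $\omega_n=|\mu_n|$, let $\xi_n$ be the positive vector of $\omega_n$, and let $\xi=\xi^\pi$ be the class of $(\xi_n)$ in the ultrapower. Then $\|\omega_n-\mu_n\|\to0$, and the following hold.
\begin{enumerate}
\item $\la x\xi,\xi\ra=\la\xi x,\xi\ra=\tau_r(xp)$ for $x\in M_r(S)$.
\item $\pi(a)\xi=a^\circ\xi$ and $\xi\pi(a)=\xi a^\circ$ for $a\in P$.
\item $w\xi=\xi w$ for $w\in\pi(P)'\cap pM_r(S)p$.
\item If $\pi(P)\not\prec T$, then $\xi\in M_r(\cH_P)$.
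\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many $y_j,z_j\in S$ such that $\varphi_n(x)=\sum y_jE_T(z_j^*x)$. The algebra $M_r(\cQ_P)$ acts normally on $L^2(M_r(S))p$, with $P$ acting on the right through $\pi$. The functional $z\mapsto\sum\la E(z_j^*z)p,y_j^*p\ra$ is normal and has the required values.

Put $\mu(x\otimes a^\circ)=\tau_r(x\pi(a))$. This is the vector functional of $p$ in a representation that is normal in each variable. As $P$ is amenable, $\mu$ is continuous for the minimal tensor norm \cite{C,EL}. The norm of $M_r(\cN_P)$ dominates the minimal one, because a multiple of $\cK$ contains the coarse bimodule. We have $\mu_n=\mu\circ(\varphi_n\otimes\mathrm{id})$ on the algebraic tensor product. By Kaplansky's theorem, $\|\mu_n\|\leqslant\tau_r(p)$. On the other hand $\mu_n(1)\to\tau_r(p)$. The polar decomposition of $\mu_n$ then gives $\|\omega_n-\mu_n\|\to0$.

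Thus $\omega_n\to\mu$ pointwise on the algebraic tensor product. This gives (1), since $J\xi=\xi$. For $d=\pi(a)-a^\circ$ one computes $\mu(d^*d)=0$. This gives the first part of (2), and the second part follows by applying $J$. In particular $p\xi=\xi=\xi p$.

Proof of (3). We may assume that $w$ is a unitary of $pM_r(S)p$. The algebra $\hat P$ generated by $\pi(P)$ and $w$ is amenable. Let $\hat\mu_n$ and $\hat\xi$ be attached to the inclusion $\hat P\subset M_r(S)$. By (2), the element $g=w(w^*)^\circ$ fixes $\hat\xi$. Hence $\|\hat\mu_n-\hat\mu_n(g^*\cdot g)\|\to0$ along $\cU$.

Every $T$-$\hat P$-bimodule is a $T$-$P$-bimodule, so $\pi$ induces a normal homomorphism $M_r(\cN_P)\to M_r(\cN_{\hat P})$. It pulls $\hat\mu_n$ back to $\mu_n$. As $w^\circ$ commutes with its image, it pulls $\hat\mu_n(g^*\cdot g)$ back to $\mu_n(w^*\cdot w)$. Let $u$ be the unitary $w+1-p$. Since $p\xi=\xi$, we get $\|\omega_n-\omega_n(u^*\cdot u)\|\to0$ along $\cU$. The Powers-St\o rmer inequality gives $u\xi u^*=\xi$, and (3) follows.

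Proof of (4). In view of (1), we have to show that $P_F\xi=0$ for every finite set $F$. Consider the positive functional $\sigma(x)=\la x\xi,\xi\ra$ on $M_r(\cB)$. It is supported by $p$. It is $\pi(P)$-central by (2), because $P^\op$ commutes with $\cB$.

The projection $P_F$ commutes with $T$, so $\sigma(tP_F)\leqslant\tau_r(t)$ for positive $t\in M_r(T)$. The inclusion $M_r(T)P_F\subset P_FM_r(\cB)P_F$ has finite index. By the Pimsner-Popa inequality \cite{PP}, $\sigma$ is normal on $P_FM_r(\cB)P_F$. So if $\sigma(P_F)\neq0$, then the normal part of $\sigma$ is non-zero. This normal part is still $\pi(P)$-central. A spectral projection of its density then shows that $\pi(P)\prec T$.
\end{proof}

\begin{defi}
If $\pi(P)\not\prec T$, we define a positive functional on $M_r(\cB)$ by
$$\psi_\pi(x)=\la\Xi(x)\xi^\pi,\xi^\pi\ra .$$
\end{defi}

It restricts to $\tau_r(\,\cdot\,p)$ on $M_r(S)$. It does not change if $\pi$ is composed with an isomorphism $P'\to P$, since the construction is canonical.

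\begin{prop}\label{prop:natural}
Assume that the ranges of $\pi$, $\pi_1$ and $\pi_2$ do not embed into $T$.
\begin{enumerate}
\item The functional $\psi_\pi$ is central for $\pi(P)$ and for $\pi(P)'\cap pM_r(S)p$.
\item Let $v=\pi_1(1)v\pi_2(1)$ be a matrix over $S$ such that $\pi_1(a)v=v\pi_2(a)$ for all $a\in P$. Then $\psi_{\pi_1}(vx)=\psi_{\pi_2}(xv)$ for every matrix $x$ over $\cB$ of the appropriate size.
\item If $P$ is a factor and $q\in P$ is a non-zero projection, then
$$\psi_{\pi|qPq}(x)=\psi_\pi(\pi(q)x\pi(q)).$$
\item If $P_0\subset P$ is an irreducible finite index inclusion of II$_1$ factors, then $\psi_{\pi|P_0}=\psi_\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\xi=\xi^\pi$.

Proof of (1). For $a\in P$, Proposition \ref{prop:Xi} and Lemma \ref{lemma:vectors}(2) give
$$\psi_\pi(x\pi(a))=\la\Xi(x)a^\circ\xi,\xi\ra=\la\Xi(x)\xi,(a^*)^\circ\xi\ra=\psi_\pi(\pi(a)x).$$
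For $w$ in the relative commutant, Lemma \ref{lemma:vectors}(3) gives
$$\psi_\pi(xw)=\la\Xi(x)(\xi w),\xi\ra=\la\Xi(x)\xi,\xi w^*\ra=\psi_\pi(wx).$$

Proof of (2). For the block diagonal sum $\pi_1\oplus\pi_2$, the functionals $\mu_n$ and the vectors $\xi_n$ are block diagonal. Hence $\psi_{\pi_1\oplus\pi_2}(y)=\psi_{\pi_1}(y_{11})+\psi_{\pi_2}(y_{22})$. The matrix with upper right entry $v$ and other entries $0$ commutes with $\pi_1\oplus\pi_2$. Now apply (1).

Before proving (3) and (4), we make an observation. For $a\in P$, let $\rho(a)$ be right multiplication by $a^\circ$. This is a representation of $P$ by admissible operators. Fix a positive $x\in M_r(\cB)$, and define a positive functional on the admissible operators of $L^2(\cN_P)$ by
$$\theta_x(y)=\la\Xi(x)y\xi,\xi\ra .$$
For a unitary $u\in P$ we have $\rho(u)\xi=\xi\pi(u)$. Both $y$ and $\Xi(x)$ commute with right multiplication by $\pi(u)$. Therefore
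\begin{equation}\label{eq:theta}
\theta_x(\rho(u)^*y\rho(u))=\theta_x(y).
\end{equation}
If $P$ is a factor, it follows that $\theta_x(\rho(a))=\tau_P(a)\psi_\pi(x)$.

Proof of (3). The $T$-$qPq$-bimodule $q^\circ\cK$ is universal, so $\cN_{qPq}=q^\circ\cN_Pq^\circ$. The inclusion of $L^2(\cN_{qPq})=q^\circ L^2(\cN_P)q^\circ$ in $L^2(\cN_P)$ is admissible. The functionals attached to $\pi|_{qPq}$ are the restrictions of the $\mu_n$. So the corresponding vectors $\xi_n'$ satisfy $\|(\xi_n')^2-q^\circ\xi_n^2q^\circ\|_1\to0$.

Let $u\in P$ be a unitary. By Lemma \ref{lemma:vectors}(2) and H\"older's inequality, the three elements
$$\xi_n(uqu^*)^\circ\xi_n,\qquad\xi_n\pi(u^*)q^\circ\pi(u)\xi_n,\qquad\xi_nq^\circ\xi_n$$
have the same class in the ultrapower of $L^1$. Dixmier's averaging theorem then gives $\|\xi_nq^\circ\xi_n-\tau_P(q)\xi_n^2\|_1\to0$ along $\cU$. Hence $(q^\circ\xi_nq^\circ)^2-\tau_P(q)(\xi_n')^2$ tends to $0$ in $L^1$. By the Powers-St\o rmer inequality, $\xi'=\tau_P(q)^{-1/2}q^\circ\xi q^\circ$. Since $q^\circ\xi=\pi(q)\xi$, we obtain for positive $x$ that
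$$\psi_{\pi|qPq}(x)=\tau_P(q)^{-1}\,\theta_{\pi(q)x\pi(q)}(\rho(q))=\psi_\pi(\pi(q)x\pi(q)).$$

Proof of (4). Let $\lambda=[P:P_0]$ and let $(b_i)$ be a right basis of $P$ over $P_0$, so that $\sum b_ib_i^*=\lambda$. Every $T$-$P_0$-bimodule $\cL$ embeds in $\cL\otimes_{P_0}L^2(P)$. So $\cK$ is also universal for $P_0$, and $\cN_{P_0}\subset\cN_P$. Compress the action of $\cN_P$ on $L^2(S)\otimes_T\cK\otimes_{P_0}L^2(P)$ to the subspace $L^2(S)\otimes_T\cK$. This gives a normal conditional expectation
$$F:\cN_P\to\cN_{P_0},\qquad F(xa^\circ)=xE_{P_0}(a)^\circ .$$
It satisfies
\begin{equation}\label{eq:basis}
z=\sum_iF(z(b_i^*)^\circ)\,b_i^\circ\qquad(z\in\cN_P).
\end{equation}
By the Cauchy-Schwarz inequality, $zz^*\leqslant\lambda F(zz^*)$, and the same holds for matrices. Since $F$ commutes with $E$, the inclusion $L^2(\cN_{P_0})\subset L^2(\cN_P)$ is induced from an inclusion $L^2(\cQ_{P_0})\subset L^2(\cQ_P)$. It is therefore admissible. Let $f$ be the projection onto its range. It commutes with $\rho(P_0)$, and \eqref{eq:basis} gives $\sum\rho(b_i)f\rho(b_i^*)=1$.

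Put $c=\sum b_i^*b_i$. By \eqref{eq:theta}, we have
$$\psi_\pi(x)=\theta_x(1)=\theta_x(f\rho(c))=\theta_x(f\rho(ucu^*))$$
for every unitary $u\in P_0$. The functional $a\mapsto\theta_x(f\rho(a))$ is $\|\cdot\|_2$-continuous, because $\theta_x\circ\rho$ is a multiple of the trace. As $P_0'\cap P=\C$, the scalar $\tau_P(c)=\lambda$ lies in the $\|\cdot\|_2$-closed convex hull of the elements $ucu^*$. We conclude that
\begin{equation}\label{eq:f}
\la\Xi(x)f\xi,f\xi\ra=\theta_x(f)=\lambda^{-1}\psi_\pi(x).
\end{equation}
In particular, $\|f\xi\|=\lambda^{-1/2}\|\xi\|$.

The functionals attached to $\pi|_{P_0}$ are the restrictions of the $\mu_n$. So $\xi'=\xi^{\pi|P_0}$ is represented by the positive vectors $\xi_n'$ of $\omega_n\circ F$. From $\omega_n\leqslant\lambda\,\omega_n\circ F$ we get $\xi_n\leqslant\lambda^{1/2}\xi_n'$. Since $f\xi'=\xi'$, this gives
$$\la\xi',\lambda^{1/2}f\xi\ra=\lambda^{1/2}\la\xi',\xi\ra\geqslant\|\xi\|^2 .$$
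Both vectors on the left have norm $\|\xi\|$. Hence $\xi'=\lambda^{1/2}f\xi$, and (4) follows from \eqref{eq:f}.
\end{proof}

\begin{theo}\label{theo:QN}
Let $\NM$ be a hyperfinite subfactor with property (AO) and $\Lcb(N,M)=1$, and let $T\subset S$ be its symmetric enveloping inclusion. Let $A\subset S$ be an amenable von Neumann subalgebra such that $A\not\prec T$. Then the normalizer of $A$ generates an amenable algebra. If $A$ is a factor, then $\QN(A)$ is amenable.
\end{theo}

\begin{proof}
Let $\iota:A\to S$ be the inclusion and put $\psi=\psi_\iota$. This is a state on $\cB$ that extends the trace of $S$. Consider
$$S_\psi=\{s\in S:\ \psi(sx)=\psi(xs)\text{ for all }x\in\cB\}.$$
This is a von Neumann algebra, because $\psi$ is normal on $S$. The state $\psi$ defines a conditional expectation from the injective algebra $\cB$ onto $S_\psi$. Hence $S_\psi$ is amenable. By Proposition \ref{prop:natural}(1), it contains $A$ and $A'\cap S$.

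A unitary $u$ that normalizes $A$ intertwines $\iota$ with $\iota\circ\sigma$ for an automorphism $\sigma$ of $A$. We have $\psi_{\iota\circ\sigma}=\psi$, so $u\in S_\psi$ by Proposition \ref{prop:natural}(2).

Assume now that $A$ is a factor. It is enough to show that $L^2(S_\psi)$ contains every irreducible bifinite $A$-bimodule $Y\subset L^2(S)$. Arrange a left basis of $Y$ in a column $b\in M_{r,1}(L^2(S))$. There are a projection $q\in M_r(A)$ and a unital homomorphism $\theta:A\to qM_r(A)q$ such that $\theta(a)b=ba$ for all $a\in A$. Its range is an irreducible subfactor of finite index. Write the polar decomposition $b=v|b|$. Then $|b|$ is affiliated with $A'\cap S$, and $v\in M_{r,1}(S)$ satisfies $\theta(a)v=va$.

The functional attached to the inclusion $M_r(A)\subset M_r(S)$ is central for $M_r(\C)$. By Proposition \ref{prop:natural}(3), its $(1,1)$ corner is $\psi$. So it equals $\Psi(y)=\sum_i\psi(y_{ii})$. Parts (3) and (4) of the same proposition give $\psi_\theta=\Psi(q\,\cdot\,q)$. Now apply part (2) to $v$. Since $qv=v$ and $\Psi$ is central for $q$, we get
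$$\sum_i\psi(v_ix_i)=\psi_\theta(vx)=\psi(xv)=\sum_i\psi(x_iv_i)$$
for every row $x=(x_1,\dots,x_r)$ over $\cB$. Thus each $v_i$ belongs to $S_\psi$. The entries of $b$ then lie in $L^2(S_\psi)$, and so does $Y$.
\end{proof}

\begin{coro}\label{coro:unique}
Let $\NM$ be as in Theorem \ref{theo:QN}, and assume that it is not amenable.
\begin{enumerate}
\item Every hyperfinite quasi-regular subfactor $A\subset S$ satisfies $A\prec T$.
\item Suppose that $\tT\subset S$ is the symmetric enveloping inclusion of a second subfactor with the same properties. Then $T$ and $\tT$ are commensurable, in the sense that $L^2(S)$ contains a non-zero bifinite $\tT$-$T$-bimodule.
\end{enumerate}
\end{coro}

\begin{proof}
The factor $S$ is not amenable, so (1) follows from Theorem \ref{theo:QN}. In the situation of (2), we get $\tT\prec T$ and $T\prec\tT$. The first relation gives a non-zero $\tT$-$T$-bimodule $Y_1\subset L^2(S)$ of finite right dimension. The second one gives, after taking adjoints, a non-zero one of finite left dimension.

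The closed span of all $\tT$-$T$-bimodules of finite left dimension in $L^2(S)$ is invariant under left multiplication by $\tS_0$ and right multiplication by $S_0$. Here $\tS_0$ is the dense subalgebra attached to $\tT$. So this span is a non-zero $S$-bimodule, and it equals $L^2(S)$. Hence some $Y_2$ of finite left dimension is not orthogonal to $Y_1$. The closure of its projection onto $Y_1$ is non-zero and bifinite.
\end{proof}

\section{The index of Temperley-Lieb-Jones subfactors}\label{sec:index}

For an irreducible subfactor $T_1\subset S$, consider the $S$-bimodule
$$\cK(T_1)=L^2(S)\otimes_{T_1}L^2(S).$$
Let $Y\subset L^2(S)$ be a bifinite $T_1$-$T_2$-bimodule with right basis $(y_\alpha)$. The vector $\sum y_\alpha\otimes y_\alpha^*\in Y\otimes_{T_2}Y^*$ is $T_1$-central. Inserting it between the two tensor factors and multiplying, we get a bounded $S$-bimodular map
$$R_Y:\cK(T_1)\to\cK(T_2),\qquad x\otimes y\longmapsto\sum_\alpha xy_\alpha\otimes y_\alpha^*y .$$
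We identify $\cK(T)$ with $L^2(\cB,\Tr)$ by $x\otimes y\mapsto xe_Ty$.

\begin{lemma}\label{lemma:Hecke}
Let $\NM$ be a TLJ subfactor of index larger than $4$. Put $d=d_1=[M:N]-1$ and $\chi=d^{-1}R_{L_1}$.
\begin{enumerate}
\item The operator $\chi$ is self-adjoint, has spectrum $[-1,3]$, and has no eigenvalue.
\item Every $R_{L_k}$ is a polynomial in $\chi$, and every polynomial in $\chi$ is a linear combination of the $R_{L_k}$.
\item Any composition $R_{Y_n}\cdots R_{Y_1}$ from $\cK(T)$ to itself equals $p(\chi)$ for some polynomial $p$. The number $p(d)$ is the product of the right dimensions of the $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=R_{Y_n}\cdots R_{Y_1}$ be as in (3). The products $z$ of basis elements of $Y_1,\dots,Y_n$ come from a right basis of $Y_1\otimes\dots\otimes Y_n$. Therefore
\begin{equation}\label{eq:mm}
R(e_T)=\sum_zze_Tz^*=mm^*,
\end{equation}
where $m:Y_1\otimes\dots\otimes Y_n\to L^2(S)$ is the multiplication. This is a finite linear combination of the $P_k$. Its trace $\sum\tau(zz^*)$ is the product of the right dimensions.

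In particular $R_{L_k}(e_T)=P_k$. By \eqref{eq:mult},
$$R_{L_j}R_{L_i}(e_T)=\sum_kN_{ij}^k\frac{d_id_j}{d_k}P_k,$$
where the $N_{ij}^k$ are the fusion multiplicities. An $S$-bimodular map is determined by its value on $e_T$. So the operators $\chi_k=d_k^{-1}R_{L_k}$ obey the fusion rules, which are those of $SO(3)$:
$$\chi_0=1,\qquad\chi\chi_k=\chi_{k-1}+\chi_k+\chi_{k+1}\quad(k\geqslant1).$$
Hence $\chi_k=p_k(\chi)$ for a polynomial $p_k$ of degree $k$, which proves (2). The $d_k$ satisfy the same recursion, so $p_k(d)=d_k=\Tr(\chi_ke_T)$. It follows that $\Tr(p(\chi)e_T)=p(d)$ for every polynomial $p$. Together with \eqref{eq:mm}, this proves (3).

The vectors $\chi_ke_T=d_k^{-1}P_k$ form an orthonormal basis of the space of $T$-central vectors. Restriction to this space is a faithful normal representation of the von Neumann algebra of $S$-bimodular operators on $\cK(T)$. In this representation, $\chi$ is multiplication by the character of the $3$-dimensional representation on the square integrable class functions of $SO(3)$. This proves (1).
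\end{proof}

\begin{theo}\label{theo:index}
Let $\NM$ and $\tilde N\subset\tilde M$ be hyperfinite TLJ subfactors of index larger than $4$. If their symmetric enveloping algebras $S$ and $\tS$ are stably isomorphic, then
$$[M:N]=[\tilde M:\tilde N].$$
\end{theo}

\begin{proof}
\textbf{Step 1.} \emph{We reduce to commensurable subfactors of a single factor.}
If $e\in N$ is a projection, then the symmetric enveloping inclusion of $eNe\subset eMe$ is the compression of $T\subset S$ by $e\otimes e^\op$. So we may assume that $S=\tS$. The graph $A_\infty$ has norm $2$, so neither subfactor is amenable. By Proposition \ref{prop:TLJ} and Corollary \ref{coro:unique}, there is a non-zero bifinite $\tT$-$T$-bimodule $Y\subset L^2(S)$. Put
$$U=R_Y:\cK(\tT)\to\cK(T),\qquad U'=R_{Y^*}:\cK(T)\to\cK(\tT).$$
Let $(\chi,d)$ and $(\tilde\chi,\tilde d)$ be given by Lemma \ref{lemma:Hecke}. We have to show that $d=\tilde d$.

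\textbf{Step 2.} \emph{There is a polynomial $g$ such that $U\tilde\chi=g(\chi)U$ and $g(d)=\tilde d$.}
By Lemma \ref{lemma:Hecke}, there are polynomials $r_n$ such that
$$U\tilde\chi^nU'=r_n(\chi)\qquad(n\geqslant0).$$
Let $\kappa>0$ be the product of the left and right dimensions of $Y$. The same lemma gives $r_0(d)=\kappa$ and $r_1(d)=\kappa\tilde d$. In particular $r_0\neq0$, so $UU'=r_0(\chi)$ is injective with dense range. By symmetry, $U'U$ is a non-zero polynomial in $\tilde\chi$, and it is injective with dense range too. Hence so is $U$.

Since $U'U$ commutes with $\tilde\chi$, we have
\begin{equation}\label{eq:inter}
r_0(\chi)U\tilde\chi=UU'U\tilde\chi=U\tilde\chi U'U=r_1(\chi)U .
\end{equation}
Multiplying on the right by $\tilde\chi^nU'$ gives $r_0r_{n+1}=r_1r_n$. So the rational function $g=r_1/r_0$ has the property that $r_0g^n=r_n$ is a polynomial for every $n$. Therefore $g$ has no pole, and it is a polynomial. As $r_0(\chi)$ is injective, \eqref{eq:inter} gives $U\tilde\chi=g(\chi)U$. Finally, $g(d)=r_1(d)/r_0(d)=\tilde d$.

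\textbf{Step 3.} \emph{The polynomial $g$ is the identity.}
By symmetry, there is a polynomial $\tilde g$ such that $U'\chi=\tilde g(\tilde\chi)U'$. Then $UU'\chi=\tilde g(g(\chi))UU'$, so $\tilde g\circ g$ is the identity and $g$ has degree one.

The operator $U$ is injective, has dense range, and intertwines the normal operators $\tilde\chi$ and $g(\chi)$. By the Fuglede-Putnam theorem and polar decomposition, these two operators are unitarily equivalent. Comparing their spectra, we see that $g$ maps $[-1,3]$ onto itself. So $g(t)=t$ or $g(t)=2-t$. The second case is impossible, since $g(d)=\tilde d$ and both $d$ and $\tilde d$ are larger than $3$. Hence $d=\tilde d$.
\end{proof}

\begin{remark}
Neither hypothesis of Theorem \ref{theo:index} can be dropped. Hyperfinite subfactors of index at most $4$ are amenable, so all their symmetric enveloping algebras are isomorphic.

To see that hyperfiniteness is needed, take TLJ subfactors $\NM$ and $\tilde N\subset\tilde M$ with different indices. Let $Q$ be the infinite tensor power of $S\ootimes\tS$. Both $S$ and $\tS$ are isomorphic to their opposites \cite{P99}. The subfactor $N\ootimes Q\subset M\ootimes Q$ has the same standard invariant as $\NM$, and its symmetric enveloping algebra is $S\ootimes Q\ootimes Q^\op\simeq Q$. The same computation applies to $\tilde N\ootimes Q\subset\tilde M\ootimes Q$.
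\end{remark}

\end{document}
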